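\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{{\rm e}}
\renewcommand{\i}{{\rm i}}
\renewcommand{\d}{{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sS}{\mathsf S}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{Instability of rotating black strings at the mass threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

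\begin{document}

\begin{abstract}
We prove that the product of a rotating subextremal Kerr black hole with a circle of arbitrary length, or with any closed Ricci-flat manifold, is linearly unstable as a solution of the vacuum Einstein equations. This is deduced from a theorem on massive fields of spin $0$, $1$ and $2$. For every mass $\mu>0$ and every superradiant azimuthal number, these fields have infinitely many exponentially growing finite energy modes, whose frequencies tend to $\mu$ according to the Balmer formula. For spin $0$ and $1$ the background may be a general stationary axisymmetric black hole. The proof uses zero energy scattering theory for the attractive Coulomb tail of the metric, and it does not separate variables in the field equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

The subextremal Kerr black holes are now known to be stable solutions of the vacuum Einstein equations in four dimensions \cite{HHV,Hi,Sz}. The product of a Kerr metric with a circle, called a \emph{black string}, solves the same equations in five dimensions, and about it much less has been proved. The instability theorems known to us need a long circle, while Kaluza--Klein theory is concerned with short ones.

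We show here that any amount of rotation makes the string unstable, however short the circle is. The tool comes from quantum scattering. Derezi\'nski and Skibsted \cite{DS} found that a slowly decaying attractive potential has a full scattering theory at the threshold energy, including a Sommerfeld radiation condition. For a massive field the gravitational tail of a black hole is such a potential.

We first recall what is known about black strings. We then state our results for the Kerr metric. The general version is Theorem \ref{thm:main}.

\subsection{Long black strings}

Gregory and Laflamme \cite{GL} discovered that the Schwarzschild string is unstable when the circle is long compared with the horizon radius. A growing mode was constructed rigorously by Collingbourne \cite{Co}. The canonical energy criterion of Hollands and Wald \cite{HW} applies to rotating strings too, but again it detects an instability at long wavelengths. The Gregory--Laflamme mode is absent when the circle is short.

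\subsection{Rotating black strings of any length}

Marolf and Cabrera Palmer \cite{MP} and Cardoso and Lemos \cite{CL} predicted a second instability. Momentum along the circle acts as a mass, the mass binds waves to the hole, and a rotating horizon amplifies them. For gravitational perturbations this has been supported by formal expansions and by numerics \cite{BCP,DLPS}. A separation of the relevant equations was found very recently \cite{DSa}. We are not aware of an earlier proof of the instability.

Let $(\cM,g)$ be the Kerr exterior, including the future event horizon, with parameters $0<|a|<M$. Let $t$ be a Killing time function that is regular at this horizon, see Example \ref{ex:kerr}.

\begin{thm}\label{thm:string}
Let $\cY$ be a closed Ricci-flat Riemannian manifold of positive dimension, for instance a circle of any length. The linearized vacuum Einstein equations on $\cM\times\cY$ have infinitely many solutions $h$ with
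\[
\mathcal L_{\partial_t}h=-\i\omega h,\qquad \Im\omega>0,
\]
and with distinct frequencies $\omega$. They are smooth up to the horizon and square integrable, with all derivatives, on the slices $t={\rm const}$. They are not pure gauge: a gauge invariant tensor formed from $h$ grows like $\e^{t\Im\omega}$.
\end{thm}

\subsection{Massive fields}

Expansion in eigenfunctions on $\cY$ leads to the Fierz--Pauli equation for a massive field of spin $2$ on $\cM$. Its analogues for spin $0$ and $1$ are the Klein--Gordon and Proca equations. Let $\Omega$ be the angular velocity of the horizon.

\begin{thm}\label{thm:kerr}
Let $\mu>0$ and let $m$ be an integer with $m\Omega>\mu$. Each of these three equations with mass $\mu$ has, for all large $n$, a smooth finite energy mode with azimuthal number $m$ and frequency
\[
\omega_n=\mu-\frac{M^2\mu^3}{2n^2}+o(n^{-3}),\qquad \Im\omega_n>0.
\]
In particular all three equations are unstable for every mass.
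\end{thm}

For spin $0$ this effect, the black hole bomb, goes back to \cite{PT,DDR,De}. The closest rigorous result is that of Shlapentokh-Rothman \cite{SR}. He perturbs real modes of the separated Klein--Gordon equation and obtains growing modes for an open family of masses, which accumulates at the numbers $|m\Omega|$. For spin $1$ growing modes have been computed numerically \cite{Do}. For spin $1$ and $2$ we know of no earlier proof of superradiant instability at any mass.

Our results are linear, they exclude the extremal case $|a|=M$, and they give no lower bound on $\Im\omega_n$.

\subsection{Scattering at the threshold}

Far from the hole the mode equation is a perturbation of the hydrogen equation with energy $\omega^2-\mu^2$. At zero energy a Coulomb wave still oscillates, with wave number of order $r^{-1/2}$, and it carries a flux. The resolvent is controlled by weights $r^{-\beta}$ with $\beta>3/4$, see \cite{FS,DS}. On this scale the $O(r^{-2})$ terms of the metric are a compact perturbation.

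If $m\Omega>\mu$, the horizon can only emit flux. Hence there is no threshold solution that is purely incoming at infinity. This is our counterpart of the uniqueness theorem in \cite[Subsection 4.4]{DS}. It gives a uniform bound for the inverse of the mode operator on small circles around the high hydrogen levels. The states belonging to circular Kepler orbits violate this bound at the centres, so each circle encloses a mode. The flux identity then places the mode in the upper half-plane.

Several other ideas are borrowed. The limit of the Coulomb resolvent between its eigenvalues is the basis of quantum defect theory \cite{Se}. The passage from quasimodes to poles by a maximum principle is in the spirit of \cite{TZ}. At the horizon we adapt the Fredholm theory of \cite{Va,Wa}, the unique continuation argument of \cite{Ma}, and the gauge used for the flux in \cite{HW}. We prove the versions that we need.

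\subsection{Organization of the paper}

Section \ref{sec:cond} contains the conditions and the general theorem. In Section \ref{sec:fred} we realize the mode equation as a Fredholm problem. In Section \ref{sec:flux} we compute the flux through the horizon. Section \ref{sec:coul} deals with the Coulomb resolvent, and Section \ref{sec:somm} with the radiation condition at the threshold. The theorems are proved in Section \ref{sec:modes}. Appendix \ref{app} contains an estimate for degenerate elliptic systems.

\section{Conditions}\label{sec:cond}

Let $X$ be a connected $3$-manifold with compact nonempty boundary. We assume that $X$ is the union of a compact set and an \emph{end} $\{x\in\R^3\mid r=|x|>R_0\}$, and we put $X_R=X\setminus\{r>R\}$. We enlarge $R_0$ when convenient. The circle acts on $X$ with generator $\Phi$, and on the end it acts by rotations about the $x^3$-axis. Let $g$ be a Lorentzian metric on $\cM=\R_t\times X$, smooth up to $\cH=\R\times\partial X$, for which $T=\partial_t$ and $\Phi$ are Killing fields. A coefficient is called $O(r^{-j})$ if its derivatives of order $l$ are bounded by $C_lr^{-j-l}$.

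\begin{cond}\label{cond:1}
\begin{enumerate}[\normalfont (1)]
\item The slices $t={\rm const}$ are spacelike. At every interior point the span of $T$ and $\Phi$ contains a timelike vector.
\item There are $\Omega\in\R$, a rotation invariant boundary defining function $s\geq0$ on $X$, and smooth functions $\alpha_1,\alpha_2>0$ such that, with $K=T+\Omega\Phi$,
\[
\nabla s=\alpha_1K\ \text{ on }\cH,\qquad g(\nabla s,\nabla s)=\alpha_2s\ \text{ near }\cH.
\]
\item For some $M>0$ we have on the end
\[
g=-(1-2M/r)\,\d t^2+(1+2M/r)\,\d x^2+O(r^{-2}).
\]
\end{enumerate}
\end{cond}

Part (2) says that $\cH$ is a nondegenerate future Killing horizon.

\begin{example}\label{ex:kerr}
In ingoing Kerr coordinates $(v,\mathsf r,\theta,\varphi)$, with $\Delta=\mathsf r^2-2M\mathsf r+a^2$,
\[
(\mathsf r^2+a^2\cos^2\theta)\,g^{-1}=\Delta\partial_{\mathsf r}^2+2\partial_{\mathsf r}\big((\mathsf r^2+a^2)\partial_v+a\partial_\varphi\big)+\partial_\theta^2+\big(a\sin\theta\,\partial_v+\tfrac1{\sin\theta}\partial_\varphi\big)^2 .
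\]
Let $|a|<M$ and let $\mathsf r_+$ be the larger zero of $\Delta$. Put $t=v-F(\mathsf r)$, where $1\leq F'\leq(\mathsf r^2+a^2)/\Delta$, with equality on the left near $\mathsf r_+$ and on the right for large $\mathsf r$. Then $\d t$ is timelike, and so is $(\mathsf r^2+a^2)T+a\Phi$ for $\mathsf r>\mathsf r_+$. Part (2) holds with $s=\mathsf r-\mathsf r_+$ and $\Omega=a/(\mathsf r_+^2+a^2)$. Part (3) holds with $r=\mathsf r-M$ and the Boyer--Lindquist angles. The subextremal Kerr--Newman metrics are treated in the same way.
\end{example}

A field of spin $p\in\{0,1,2\}$ is a complex symmetric covariant $p$-tensor $u$. The next condition is imposed only if $p=2$.

\begin{cond}\label{cond:2}
The metric $g$ is Ricci-flat.
\end{cond}

Fix $\mu>0$ and let $P=\Delta_L+\mu^2$. Here the Lichnerowicz operator $\Delta_L$ is given for $p=0,1,2$ by $-\Box u$, by $-\Box u_a+R_a{}^bu_b$ and by $-\Box u_{ab}-2R_{acbd}u^{cd}$, respectively. The field equations are
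\begin{equation}\label{eq:field}
Pu=0,\qquad \Div u=0\ \ (p\geq1),\qquad \tr u=0\ \ (p=2).
\end{equation}

A tensor is of \emph{type} $(\omega,m)$ if $\mathcal L_Tu=-\i\omega u$ and $\mathcal L_\Phi u=\i mu$. In that case
\[
\mathcal L_Ku=-\i\sigma u,\qquad \sigma:=\omega-m\Omega .
\]
We identify such a tensor with its values on $\{t=0\}$, which form a section of a bundle over $X$. An invariant differential operator $D$ then becomes an operator $D(\omega)$ on $X$, polynomial in $\omega$. Norms are taken with respect to an invariant Hermitian metric and density, both Euclidean on the end. The Sobolev spaces $H^k$ carry no boundary condition, and $H^\infty=\bigcap_kH^k$. A \emph{mode} is a nonzero solution $u\in H^\infty$ of \eqref{eq:field} of type $(\omega,m)$.

\begin{thm}\label{thm:main}
Assume Condition \ref{cond:1}, and Condition \ref{cond:2} if $p=2$. Let $m$ be an integer with $m\Omega\neq\mu$. For all large $n$ there is a mode of type $(\omega_n,m)$, where
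\[
\omega_n=\mu-\frac{M^2\mu^3}{2n^2}+o(n^{-3}),\qquad (m\Omega-\mu)\Im\omega_n>0 .
\]
\end{thm}

From now on $m$ is fixed and $\varsigma=\operatorname{sgn}(m\Omega-\mu)$. Sections with $\mathcal L_\Phi u=\i mu$ are called \emph{$m$-sections}. We fix a closed disc $\cO$ centred at $\mu$ on which $\Re\omega>0$ and $\varsigma\Re\sigma<0$. Constants are uniform in $\omega\in\cO$.

Put
\[
Z=M\mu^2,\qquad H_Z=-\Delta_x-2Z/r,\qquad E=\omega^2-\mu^2 .
\]
Up to $O(r^{-2})$ we have $\sqrt{|g|}=1+2M/r$, $\sqrt{|g|}g^{00}=-1-4M/r$, $g^{0j}=0$ and $\sqrt{|g|}g^{ij}=\delta^{ij}$. The Christoffel symbols are $O(r^{-2})$. Hence in Cartesian components on the end
\begin{equation}\label{eq:end}
\sqrt{|g|}\,P(\omega)=H_Z-E-4ME/r+Q(\omega),
\end{equation}
where $Q(\omega)$ is a matrix differential operator of order two with coefficients $O(r^{-2})$.

The constraints in \eqref{eq:field} will be handled with the usual spin projectors. Write $(\sS\xi)_{ab}=\nabla_a\xi_b+\nabla_b\xi_a$. Let $\Pi u=u$ for $p=0$ and $\Pi u=u-\mu^{-2}\d\Div u$ for $p=1$. For $p=2$ put $\xi=\Div u$, $\psi=\Div\xi$, $\phi=\tr u-\mu^{-2}\psi$ and
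\[
\Pi u=u-\mu^{-2}\sS\xi+\mu^{-4}\nabla^2\psi-\tfrac13\big(\phi g-\mu^{-2}\nabla^2\phi\big).
\]
Under our conditions $P$ commutes with all the operations that occur here. For $p=1$ we have $\Div\Pi u=\mu^{-2}P\Div u$. For $p=2$ the identities $\Div\sS\xi=\Box\xi+\d\Div\xi$ and $\Div\nabla^2\phi=\d\Box\phi$ give
\[
\tr\Pi u=-\mu^{-4}P\psi-\tfrac13\mu^{-2}P\phi,\qquad \Div\Pi u=\mu^{-2}P\xi+\d\tr\Pi u .
\]
Thus, with invariant differential operators $D'$ and $D''$,
\begin{equation}\label{eq:proj}
P\Pi=\Pi P,\qquad \Div\Pi=D'P,\qquad \tr\Pi=D''P .
\end{equation}

\section{The stationary operator}\label{sec:fred}

In this section we show that $P(\omega)$ is a Fredholm family on $m$-sections. The operator is not elliptic in the ergoregion, so we first modify it on the other sections.

The principal symbol of $P(\omega)$ is the scalar $\mathsf g(\xi)=g^{-1}(\xi,\xi)$, $\xi\in T^*X$. Suppose that $\xi\neq0$ and $\xi(\Phi)=0$. At an interior point $\xi$ annihilates a timelike vector, so $\mathsf g(\xi)>0$. At a boundary point it annihilates the null vector $K$, so $\mathsf g(\xi)>0$ unless $\xi$ is a multiple of $\d s$.

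Choose an invariant compactly supported vector field $W$ on $X$ with $Ws=\alpha_1\Omega$ on $\partial X$. Choose an invariant cutoff $\chi_0\geq0$ that equals $1$ on the support of $W$ and wherever $T$ is not timelike. With $D_\Phi=-\i\mathcal L_\Phi$, set
\[
\tilde P(\omega)=P(\omega)+2\i\nabla_W(D_\Phi-m)+C_1\chi_0(D_\Phi^2-m^2).
\]
This operator commutes with rotations and equals $P(\omega)$ on $m$-sections. Its symbol is $\tilde{\mathsf g}(\xi)=\mathsf g(\xi)-2\xi(W)\xi(\Phi)+C_1\chi_0\xi(\Phi)^2$. By Condition \ref{cond:1} (2), $\tilde{\mathsf g}(\d s,\cdot)=0$ on $\partial X$ and $\tilde{\mathsf g}(\d s)=\alpha_2s$ nearby. For large $C_1$ the form induced by $\tilde{\mathsf g}$ on $T^*\partial X$ is positive definite. Then $\tilde{\mathsf g}$ is positive definite for small $s>0$. After increasing $C_1$, compactness makes it positive definite in the whole interior.

The vector field $\tilde{\mathsf g}(\d s,\cdot)/(\alpha_2s)$ is smooth up to the boundary. Its flow defines an invariant collar $[0,s_0[\,\times\partial X$ in which $\tilde{\mathsf g}$ has no mixed terms. We take the Hermitian bundle and the density to be products in this collar. Extend $\alpha_2$ to a positive invariant function equal to $1$ on the end, and put $L=\alpha_2^{-1}\tilde P(\omega)$. In the collar
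\begin{equation}\label{eq:collar}
L=-s\partial_s^2+B(s)+L_1,\qquad B(s)=\nabla'^*h_s\nabla' .
\end{equation}
Here $\nabla'$ is a Hermitian connection on $\partial X$, $h_s$ is a smooth family of positive definite forms on $T^*\partial X$, and $L_1$ is of first order with smooth coefficients.

\begin{lemma}\label{lem:coerc}
There is $k_0$ with the following property. If $k\geq k_0$, $\lambda\geq\lambda_k$ and $f\in H^k$, then $(L+\lambda)u=f$ has a unique solution $u\in H^{k+1}$, and $\|u\|_{H^{k+1}}\leq C_k\|f\|_{H^k}$.
\end{lemma}

The proof is given in Appendix \ref{app}. By interpolation it follows that
\begin{equation}\label{eq:apriori}
\|u\|_{H^{k+1}}\leq C_k\big(\|Lu\|_{H^k}+\|u\|\big),\qquad u\in H^{k+1},\ k\geq k_0 .
\end{equation}
Fix $k\geq\max(k_0,4)$. Let $\mathcal X_0$ be the space of $m$-sections in $H^k$. Let $\mathcal X_1$ be the space of $m$-sections $u\in H^{k+1}$ with $P(\mu)u\in H^k$, with the graph norm. Since $P(\omega)-P(\mu)$ is of first order, $P(\omega):\mathcal X_1\to\mathcal X_0$ is a holomorphic family.

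\begin{prop}\label{prop:fred}
Let $\omega\in\cO$.
\begin{enumerate}[\normalfont (i)]
\item If $u\in\mathcal X_1$ and $P(\omega)u\in H^\infty$, then $u\in H^\infty$.
\item If a smooth $m$-section satisfies $P(\omega)u=0$ on $X_{R+1}$, then $\|u\|_{C^j(X_R)}\leq C_{j,R}\|u\|_{L^2(X_{R+1})}$ for all $j$.
\item If $\omega\notin[\mu,\infty[$, then $P(\omega):\mathcal X_1\to\mathcal X_0$ is Fredholm of index zero.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Ad (i).} We have $(L+\lambda)u\in H^{k+1}$. Existence at level $k+1$ and uniqueness at level $k$ give $u\in H^{k+2}$. Now iterate.

\textbf{Ad (ii).} Apply \eqref{eq:apriori} to $u$ times a cutoff that equals $1$ on $X_R$. The commutator is controlled by interior elliptic estimates.

\textbf{Ad (iii).} For $\lambda\geq0$ the coefficients of $L+\lambda$ tend at infinity to those of $-\Delta_x+\lambda-E$, which is invertible from $H^2(\R^3)$ to $L^2(\R^3)$. Together with \eqref{eq:apriori} this gives, for some $R$,
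\[
\|u\|_{H^{k+1}}\leq C_{\omega,\lambda}\big(\|(L+\lambda)u\|_{H^k}+\|u\|_{H^1(X_R)}\big).
\]
So $L+\lambda:\mathcal X_1\to\mathcal X_0$ is semi-Fredholm for all $\lambda\geq0$. Its index is independent of $\lambda$, and it vanishes for large $\lambda$ by Lemma \ref{lem:coerc}.
\end{proof}

\section{Flux through the horizon}\label{sec:flux}

In this section we show that the flux through $\cH$ has the sign of $m\Omega-\Re\omega$. We also show that at a real frequency it vanishes only for $u=0$. For $p\geq1$ these facts need an argument, because the fibre metric is indefinite.

The field $K$ is a null normal of $\cH$. For $V,V'$ tangent to $\cH$ the form $g(\nabla_VK,V')$ is symmetric, being a second fundamental form, and antisymmetric, since $K$ is Killing. Hence
\begin{equation}\label{eq:DK}
\nabla_VK=\varpi(V)K,\qquad V\in T\cH,
\end{equation}
with a real invariant one-form $\varpi$ on $\cH$. Put $\kappa=\varpi(K)$. By \eqref{eq:DK} the flag $\R K\subset T\cH\subset T\cM$ is parallel along $\cH$. In particular $\cH$ is totally geodesic, and $R(K,V,K,V')=0$. The endomorphism $\nabla K$ preserves the flag and acts on its successive quotients by $\kappa$, $0$ and $-\kappa$.

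\subsection{The conserved current}

Let $A$ stand for $p$ indices and $A'$ for $p-1$ indices. Define
\[
j_a=\Im\big(\bar u^A\nabla_au_A-p\,\bar u^{bA'}\nabla_bu_{aA'}\big).
\]

\begin{prop}\label{prop:flux}
Let $u$ be a smooth solution of \eqref{eq:field} of type $(\omega,m)$, $\omega\in\cO$. There are a divergence free vector field $J$ on $\cM$ and a function $q\geq0$ on $\cH$ such that:
\begin{enumerate}[\normalfont (i)]
\item $\mathcal L_TJ=2(\Im\omega)J$, $J=j$ on the end, and $|J|\leq C\|u\|^2_{C^3(X_{R_0})}$ on $\{0\}\times X_{R_0}$.
\item $g(J,K)=-(\Re\sigma)\,q$ on $\cH$.
\item If $q=0$, then the pullback of $u$ to $\cH$ vanishes.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step I} (lift). Equip $\hat\cM=\cM\times\R$ with $\hat g=g+(\d x^4)^2$. Formula \eqref{eq:DK} holds also on $\hat\cH=\cH\times\R$. The tensor $U_0=\e^{\i\mu x^4}u$ solves the wave equation if $p=0$, the Maxwell equation if $p=1$, and the linearized Einstein equation if $p=2$. With $\tau=\tr U$, the last one reads
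\begin{equation}\label{eq:einstein}
\Box U_{ab}-\nabla^c\nabla_aU_{bc}-\nabla^c\nabla_bU_{ac}+\nabla_a\nabla_b\tau=0 .
\end{equation}
For any solution $U$ of the respective equation, the current
\begin{equation}\label{eq:current}
\hat J_a=\Im\big(\bar U^A\nabla_aU_A-p\,\bar U^{bA'}\nabla_bU_{aA'}\big)+\Im\big(\bar U_{ab}\nabla^b\tau+\bar\tau\nabla^bU_{ab}-\bar\tau\nabla_a\tau\big)
\end{equation}
is divergence free. The second bracket is present only for $p=2$. Indeed, in $\nabla^a\hat J_a$ the products of first derivatives add up to a real expression. The terms with second derivatives vanish by the equation and, for $p=2$, by its trace $\Box\tau=\Div\Div U$.

\textbf{Step II} (gauge). For $p=0$ let $U=U_0$. For $p=1,2$ we look for $U=U_0+\d\xi$ and $U=U_0+\sS\xi$, respectively, such that
\begin{equation}\label{eq:gauge}
K^aU_{aA'}=0\quad\text{on }\hat\cH .
\end{equation}
Here $\xi$ is to be of type $(\omega,m)$, proportional to $\e^{\i\mu x^4}$, and supported in the collar. We extend data from $\hat\cH$ by means of the collar projection and a fixed cutoff in $s$.

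For $p=1$ take $\xi=U_0(K)/(\i\sigma)$ on $\hat\cH$. For $p=2$ and $V$ tangent to $\hat\cH$, \eqref{eq:DK} gives
\[
(\sS\xi)(K,V)=V\big(\xi(K)\big)-\i\sigma\xi(V)-2\varpi(V)\xi(K).
\]
Accordingly we define on $T\hat\cH$
\[
\xi=\frac{\d f-2f\varpi+U_0(K,\cdot)}{\i\sigma},\qquad f=\frac{U_0(K,K)}{2(\kappa+\i\sigma)} .
\]
The denominators do not vanish, since $\Re\sigma\neq0$. We have $\xi(K)=f$, so $(U_0+\sS\xi)(K,\cdot)$ vanishes on $T\hat\cH$. It therefore equals $f_1\d s$ for some function $f_1$. Replacing $\xi$ by $\xi-sf_1\d t$ we obtain \eqref{eq:gauge}.

The current $\hat J$ of $U$ does not depend on $x^4$. We let $J$ be its component along $\cM$. Since $\xi$ involves at most one derivative of $u$, (i) holds.

\textbf{Step III} (flux). Let first $p=2$, and let $U_1$ be the real or the imaginary part of $U$. By \eqref{eq:gauge}, $\hat\cH$ is a null hypersurface with generator $K$ for $\hat g+\epsilon U_1$. Its expansion is $\frac\epsilon2K\tr U_1+O(\epsilon^2)$, its shear is $O(\epsilon)$, and the Ricci tensor is $O(\epsilon^2)$. At order $\epsilon$ the Raychaudhuri equation gives $K^2\tau=\kappa K\tau$, that is $\sigma(\kappa+\i\sigma)\tau=0$. So $\tau=0$ on $\hat\cH$, and the second bracket in \eqref{eq:current} does not contribute to $K^a\hat J_a$.

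For $p=1,2$, \eqref{eq:gauge} says that $U^A$ is tangent to $\hat\cH$ in each index. By \eqref{eq:DK} and \eqref{eq:gauge} we get $\bar U^{bA'}U_{aA'}\nabla_bK^a=0$ there. Differentiating \eqref{eq:gauge} along $\hat\cH$, we find $K^a\bar U^{bA'}\nabla_bU_{aA'}=0$. For the same reason
\[
\bar U^A\nabla_KU_A=\bar U^A\mathcal L_KU_A=-\i\sigma q,\qquad q:=\bar U^AU_A .
\]
By \eqref{eq:gauge}, $q$ is the squared norm of the tensor induced by $U$ on the Euclidean space $T\hat\cH/\R K$. This proves (ii), which is immediate for $p=0$.

\textbf{Step IV.} Suppose that $q=0$. Then $U$ vanishes on $T\hat\cH$. Note that $U_0(\partial_4,\cdot)=0$. For $p=1$ we get $\i\mu\xi=U(\partial_4)=0$ on $\hat\cH$. For $p=2$ we get $\i\mu\xi(V)+V(\xi(\partial_4))=0$ for all tangent $V$. The choice $V=\partial_4$ gives $\xi(\partial_4)=0$, and then $\xi(V)=0$. Since $\hat\cH$ is totally geodesic, $\sS\xi$ vanishes on $T\hat\cH$. In all cases $U_0=U=0$ on $T\hat\cH$, which is (iii).
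\end{proof}

Write the volume density of $g$ as $\d t\,\d v$. The divergence theorem yields
\begin{equation}\label{eq:balance}
2\Im\omega\int_{X_R}J^t\,\d v+\int_{r=R}J^r\,\frac{\d v}{\d r}=(m\Omega-\Re\omega)\int_{\partial X}\alpha_1q\,\frac{\d v}{\d s}.
\end{equation}

\subsection{Unique continuation from the horizon}

\begin{prop}\label{prop:uc}
In Proposition \ref{prop:flux}, if $\omega$ is real and $q=0$, then $u=0$.
\end{prop}

\begin{proof}
On covariant tensors write $\nabla_K=\mathcal L_K-\mathsf K$, where $\mathsf K$ is the derivation induced by $\nabla K$. On $\cH$ the eigenvalues of $\mathsf K$ are real, while $\sigma$ is real and nonzero.

\textbf{Step I.} We show that all components of $u$ vanish on $\cH$. Use a local null frame $K,\underline K,e_1,e_2$ along $\cH$ with $g(K,\underline K)=1$. Give $K$, $e_i$ and $\underline K$ the weights $-1$, $0$ and $1$. The weight of a component is the sum of the weights of its arguments. Let $\cF_w$ consist of the tensors whose components of weight less than $w$ vanish. This bundle depends only on the flag. Hence it is preserved by $\mathsf K$ and by covariant derivatives along $\cH$. The curvature tensor belongs to $\cF_{-1}$, because $R(K,e_i,K,e_j)=0$.

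On $\cH$ we have $\Box u=2\nabla^2_{K,\underline K}u+R(\underline K,K)u+\sum_i\nabla^2_{e_i,e_i}u$. Apply $\nabla_K=\mathcal L_K-\mathsf K$ to the tensor $\nabla u$, and note that $\nabla_{\underline K}K+\kappa\underline K$ and $\nabla_{e_i}e_i$ are tangent to $\cH$. The equation $Pu=0$ becomes
\[
2(\kappa-\i\sigma-\mathsf K)\nabla_{\underline K}u=\mu^2u+(\text{derivatives of $u$ along }\cH)+(\text{curvature terms}).
\]
Suppose that $u\in\cF_w$ along $\cH$. The right hand side lies in $\cF_{w-1}$, and hence so does $\nabla_{\underline K}u$.

Consider a component of $u$ of weight $w$. If $\underline K$ is not among its arguments, it vanishes by Proposition \ref{prop:flux} (iii). Otherwise it is $u(\underline K,A')$ with $A'$ of weight $w-1$. We have
\[
0=(\Div u)(A')=(\nabla_Ku)(\underline K,A')+(\nabla_{\underline K}u)(K,A')+\sum_i(\nabla_{e_i}u)(e_i,A').
\]
The second term has weight $w-2$ and the terms in the sum have weight $w-1$, so they vanish. The first term equals $(w\kappa-\i\sigma)u(\underline K,A')$. Thus $u\in\cF_{w+1}$. Induction from $w=-p$ gives $u=0$ on $\cH$.

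\textbf{Step II.} If $u=s^lv$ with $v$ smooth and $l\geq1$, then
\[
Pu=-ls^{l-1}\big((l-1)\alpha_2+\Box s-2\alpha_1(\i\sigma+\mathsf K)\big)v+O(s^l).
\]
The matrix in brackets is invertible on $\cH$, so $v$ vanishes there. Hence $u$ vanishes to infinite order at $\partial X$.

\textbf{Step III.} Put $y=-\ln s$ and $\mathsf B(y)=sB(s)$, and let a prime denote $\partial_y$. By \eqref{eq:collar}, with norms in $L^2(\partial X)$,
\begin{equation}\label{eq:diffineq}
\|u''-\mathsf Bu\|\leq C\big(\|u\|+\|u'\|+\langle u,\mathsf Bu\rangle^{1/2}\big).
\end{equation}
For some $y_0$ we have $-\mathsf B'\geq\mathsf B/2$ on $y\geq y_0$. Let $v=\e^{\lambda y}\theta(y)u$, where $\theta=0$ for $y\leq y_0$ and $\theta=1$ for $y\geq y_0+1$. By Step II, $v$ decays faster than any exponential. With $S=\partial_y^2+\lambda^2-\mathsf B$ we have $\e^{\lambda y}(\partial_y^2-\mathsf B)\theta u=Sv-2\lambda v'$. Integrating also in $y$, we find
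\begin{align*}
\|Sv-2\lambda v'\|^2&=\|Sv\|^2+4\lambda^2\|v'\|^2-2\lambda\langle v,\mathsf B'v\rangle,\\
\lambda^2\|v\|^2&=\langle v,Sv\rangle+\|v'\|^2+\langle v,\mathsf Bv\rangle .
\end{align*}
So for $\lambda\geq1$
\[
\lambda\big(\lambda^2\|v\|^2+\|v'\|^2+\langle v,\mathsf Bv\rangle\big)\leq C\|Sv-2\lambda v'\|^2 .
\]
For large $\lambda$ the terms coming from \eqref{eq:diffineq} are absorbed on the left. The terms with derivatives of $\theta$ are $O(\e^{2\lambda(y_0+1)})$. Letting $\lambda\to\infty$ we get $u=0$ for $y>y_0+1$. In the interior $L$ is elliptic with a real scalar principal symbol, so Aronszajn's unique continuation theorem \cite{Ar} gives $u=0$ on $X$.
\end{proof}

\section{The Coulomb resolvent near the threshold}\label{sec:coul}

In this section we work on $\R^3$. The spectrum of $H_Z$ consists of $[0,\infty[$ and the eigenvalues $-Z^2/n^2$. We study
\[
G_\nu=(H_Z+Z^2/\nu^2)^{-1},\qquad |\nu-n|=\delta,
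\]
for fixed $\delta\in\,]0,\frac12[$ and large $n$. Put
\[
\beta=\tfrac78,\qquad \varrho_n=\min(1+r,n^2),\qquad \|u\|_{\pm,n}=\|\varrho_n^{\pm\beta}u\| .
\]
We allow $n=\infty$, and we denote the corresponding spaces by $L^{2,\pm\beta}$. On $X$ we use the same notation, with $r:=R_0$ on $X_{R_0}$. Let
\[
N_R(u)^2=\sup_{1\leq R'\leq R}R'^{-1/2}\int_{r<R'}\big(|\nabla u|^2+r^{-1}|u|^2\big)\d x .
\]

\subsection{Uniform bounds}

\begin{lemma}\label{lem:bound}
There are $\epsilon_0,C>0$ such that for large $n$ and $|\nu-n|=\delta$
\[
\|G_\nu f\|_{-,n}+N_{\epsilon_0n^2}(G_\nu f)\leq C\|f\|_{+,n}.
\]
\end{lemma}

\begin{proof}
In Steps I and II we assume only that $|\nu-n|\leq2$. Then $E=-Z^2/\nu^2$ obeys $|E|\leq Cn^{-2}$ and $|\Im E|\leq Cn^{-3}$. Let $u\in H^2$ and $f=(H_Z-E)u$.

\textbf{Step I.} Suppose that $u$ is supported in $r\leq2\epsilon_0n^2$. We claim that for small $\epsilon_0$
\begin{equation}\label{eq:mor}
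N_\infty(u)\leq C\|f\|_{\mathcal B},\qquad \|f\|_{\mathcal B}:=\|f\|_{L^2(r<1)}+\sum_{j\geq0}2^{3j/4}\|f\|_{L^2(2^j<r<2^{j+1})}.
\end{equation}
By density we may assume that $u$ is smooth. Put $\rho=\sqrt r$, $w=\rho^{3/2}u$ and $F=4\rho^{7/2}f$, and regard $w$ and $F$ as functions of $\rho$ with values in $L^2(S^2)$. With $\Gamma=\frac34-4\Delta_{S^2}>0$ the equation reads
\[
-w''+\rho^{-2}\Gamma w-(8Z+4E\rho^2)w=F .
\]
The function $e=\|w'\|^2+(8Z+4\rho^2\Re E)\|w\|^2-\rho^{-2}\langle w,\Gamma w\rangle$ vanishes at $0$ and for large $\rho$. It satisfies
\[
e'=2\rho^{-3}\langle w,\Gamma w\rangle+8\rho\Re E\,\|w\|^2-2\Re\langle w',F+4\i\rho^2(\Im E)w\rangle .
\]
Integrating from $\rho$ to $\infty$, we see that both $\sup e$ and $2\int\rho^{-3}\langle w,\Gamma w\rangle\d\rho$ are at most
\[
I=\int_0^\infty\big(8|E|\rho\|w\|^2+8|\Im E|\rho^2\|w\|\|w'\|+2\|w'\|\|F\|\big)\d\rho .
\]
For small $\epsilon_0$ we have $8Z+4\rho^2\Re E\geq4Z$ on the support of $w$. Averaging $e$ therefore gives
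\[
\mathcal A^2:=\sup_{\Theta\geq1}\frac1\Theta\int_0^\Theta\big(\|w'\|^2+4Z\|w\|^2+\rho^{-2}\langle w,\Gamma w\rangle\big)\d\rho\leq2I .
\]
Since $\rho^2\leq2\epsilon_0n^2$, the first two terms of $I$ are at most $C\epsilon_0\mathcal A^2$. A dyadic decomposition bounds the third by $C\mathcal A\|f\|_{\mathcal B}$. Finally $N_\infty(u)\leq C\mathcal A$ by the change of variables. This proves \eqref{eq:mor}.

\textbf{Step II.} For general $u$ apply \eqref{eq:mor} to $\theta(r/\epsilon_0n^2)u$, where $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty[$. For $r\sim n^2$ both the potential and $E$ are $O(n^{-2})$. So the Caccioppoli inequality bounds $\|\nabla u\|$ on the support of $\theta'$ by $C(n^{-1}\|u\|+n\|f\|_{L^2(r\sim n^2)})$. The commutator with $\theta$ thus has $\mathcal B$-norm at most $C(n^{-3/2}\|u\|+\|f\|_{+,n})$. Since $\beta>3/4$ we obtain
\begin{equation}\label{eq:mor2}
\|u\|_{-,n}+N_{\epsilon_0n^2}(u)\leq C\big(\|f\|_{+,n}+n^{-3/2}\|u\|\big).
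\end{equation}

\textbf{Step III.} For $\nu=n+\i$ we have $|\Im E|\geq cn^{-3}$, and hence $n^{-3}\|u\|^2\leq C\|f\|_{+,n}\|u\|_{-,n}$. Together with \eqref{eq:mor2} this gives $\|G_{n+\i}f\|\leq Cn^{3/2}\|f\|_{+,n}$. For $|\nu-n|=\delta$ the spectral theorem gives $\|G_\nu\|\leq Cn^3$, and the resolvent identity then gives $\|G_\nu f\|\leq C\|G_{n+\i}f\|$. Insert these bounds into \eqref{eq:mor2}.
\end{proof}

\subsection{Limits}

For $z\in\C$ let $G(z)$ be the operator that acts on $r$ times the $\ell$th partial wave with the kernel
\begin{equation}\label{eq:kernel}
-\pi\sqrt{rr'}\,J_{2\ell+1}\big(\sqrt{8Zr_<}\big)\,\big(Y_{2\ell+1}+zJ_{2\ell+1}\big)\big(\sqrt{8Zr_>}\big).
\end{equation}
Here $r_<=\min(r,r')$ and $r_>=\max(r,r')$. At first $G(z)$ is defined on the space $\mathcal D$ of finite sums of partial waves in $C_c^\infty(\R^3\setminus\{0\})$.

We write $v=O_*(r^{-b})$ if $R^{2b-3}\int_{R<r<2R}|v|^2\d x$ is bounded as $R\to\infty$, and $v=o_*(r^{-b})$ if it tends to zero.

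\begin{lemma}\label{lem:limit}
The operator $G(z)$ extends to a bounded map $L^{2,\beta}\to L^{2,-\beta}$. Let $f\in L^{2,\beta}$.
\begin{enumerate}[\normalfont (i)]
\item If $n\to\infty$, $|\zeta_n|=\delta$ and $\zeta_n\to\zeta$, then $G_{n+\zeta_n}f\to G(\cot\pi\zeta)f$ in $L^2_{\rm loc}$.
\item The function $u=G(\i\varsigma)f$ satisfies
\begin{equation}\label{eq:rad}
u=O_*(r^{-3/4}),\qquad \partial_xu+\i\varsigma\sqrt{2Z/r}\,\frac xr\,u=o_*(r^{-5/4}).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N=2\ell+1$, $b=\ell+1-\nu$ and $y=2Zr$. In terms of the Kummer functions $\mathsf M$ and $\mathsf U$, the partial wave kernel of $G_\nu$ is
\[
\frac{\Gamma(b)}{N!}\Big(\frac{2Z}\nu\Big)^N(rr')^{\ell+1}\e^{-Z(r+r')/\nu}\,\mathsf M(b,N+1,y_</\nu)\,\mathsf U(b,N+1,y_>/\nu).
\]
By \cite[13.2.9]{OL}, with $\psi$ the digamma function and $c_j=\psi(j+1)+\psi(N+j+1)$,
\begin{align*}
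\Gamma(b)\mathsf U(b,N+1,y/\nu)={}&\frac{\Gamma(b)}{\Gamma(b-N)}\sum_{j\geq0}\frac{(b)_j(y/\nu)^j}{(N+j)!\,j!}\Big(\ln\frac y\nu+\psi(b+j)-c_j\Big)\\
&+\sum_{j=1}^N\frac{(j-1)!\,(1-b+j)_{N-j}}{(N-j)!}\Big(\frac\nu y\Big)^j .
\end{align*}
Let $\nu=n+\zeta_n$. Then $(b)_j\nu^{-j}\to(-1)^j$ and $\nu^{-N}\Gamma(b)/\Gamma(b-N)\to-1$. The reflection formula $\psi(b+j)=\psi(\nu-\ell-j)+\pi\cot\pi\nu$ gives $\psi(b+j)-\ln\nu\to\pi\cot\pi\zeta$. We may pass to the limit term by term, because $|(b)_j\nu^{-j}|\leq C^j(N+j)!$ and $|\psi(b+j)-\ln\nu|\leq C\ln(2+j)$. The resulting series are those of $J_N$ and $Y_N$ at $2\sqrt y$, see \cite[10.2.2, 10.8.1]{OL}. Thus the kernel converges, locally uniformly in $r,r'>0$, to \eqref{eq:kernel} with $z=\cot\pi\zeta$. This proves (i) for $f\in\mathcal D$.

Lemma \ref{lem:bound} now gives
\[
\|G(z)f\|_{-,\infty}+N_\infty(G(z)f)\leq C_z\|f\|_{+,\infty},\qquad f\in\mathcal D,
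\]
for these values of $z$. Since $G(z)$ is affine in $z$, the bound holds for all $z$. The extension and (i) follow by density.

For $f\in\mathcal D$ and large $r$, the partial waves of $G(\i\varsigma)f$ are multiples of $r^{-1/2}$ times a Hankel function. They behave like $r^{-3/4}\exp(-\i\varsigma\sqrt{8Zr})$, and this asymptotics may be differentiated. So \eqref{eq:rad} holds. It is preserved under limits in the norm $N_\infty$, which proves (ii).
\end{proof}

\section{Sommerfeld radiation condition at the threshold}\label{sec:somm}

We return to the black hole. In this section we prove uniqueness at $\omega=\mu$ and deduce a bound on the circles $|\nu-n|=\delta$. The constraints in \eqref{eq:field} are not assumed here.

\subsection{Uniqueness}

\begin{prop}\label{prop:somm}
Let $u$ be a smooth solution of $Pu=0$ of type $(\mu,m)$ whose Cartesian components satisfy \eqref{eq:rad}. Then $u=0$.
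\end{prop}

\begin{proof}
We use induction on $p$. By \eqref{eq:end} and elliptic estimates on balls of radius $\sqrt r$, we have $\partial_x^\gamma u=O_*(r^{-3/4-|\gamma|/2})$. Hence
\[
(\Div u)_{A'}=\i\mu u_{0A'}+v_{A'},\qquad v=O_*(r^{-5/4}),\quad \partial_xv=O_*(r^{-7/4}).
\]
So $\Div u$ satisfies \eqref{eq:rad}, and the same is true of $\tr u$. Both are annihilated by $P$, so they vanish by the induction hypothesis. Thus $u$ solves \eqref{eq:field}, and $u_{0A'}=O_*(r^{-5/4})$.

Since $\Div u=0$, the second term of $j_a$ equals $-p\nabla^b\Im(\bar u_b{}^{A'}u_{aA'})$. This is the divergence of a stationary two-form, so it has no flux through the spheres $r={\rm const}$. In the first term of $j_a$ we use \eqref{eq:rad} and
\[
\bar u^Au_A=|u|^2+O\Big(r^{-1}|u|^2+\sum_{A'}|u_{0A'}|^2\Big).
\]
Averaging \eqref{eq:balance} over the radii in $[R,2R]$, we obtain
\[
(m\Omega-\mu)\int_{\partial X}\alpha_1q\,\frac{\d v}{\d s}=-\frac\varsigma R\int_{R<r<2R}\sqrt{2Z/r}\,|u|^2\d x+o(1).
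\]
Multiplying by $\varsigma$ and letting $R\to\infty$ we get $q=0$. Now apply Proposition \ref{prop:uc}.
\end{proof}

Fix a radial cutoff $\chi$ with $\chi=0$ on $X_{R_0+1}$ and $\chi=1$ for $r\geq R_0+2$. Let $\mathcal N$ be the space of smooth $m$-sections $u\in L^{2,-\beta}$ with $P(\mu)u=0$. By Proposition \ref{prop:fred} (ii) it is a Hilbert space. For $u\in\mathcal N$ put
\[
\mathsf Cu=H_Z\chi u=[H_Z,\chi]u-\chi Q(\mu)u,\qquad \mathsf T(z)u=\chi u-G(z)\mathsf Cu .
\]

\begin{lemma}\label{lem:disc}
The set $\Sigma$ of those $z\in\C$ for which $\mathsf T(z)$ is not injective on $\mathcal N$ is discrete.
\end{lemma}

\begin{proof}
On the unit ball of $\mathcal N$ all derivatives are locally bounded. By ellipticity on the end, those of order at most two are bounded in $L^{2,-\beta}$. Since $\beta<1$, the map $\mathsf C:\mathcal N\to L^{2,\beta}$ is compact. Multiplication by $1-\chi$ is compact too. Hence $\mathsf T(z):\mathcal N\to L^{2,-\beta}(\R^3)$ has closed range and a finite dimensional kernel for every $z$.

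For an affine family of semi-Fredholm operators the nullity is constant in a punctured neighbourhood of each point, and there it does not exceed the nullity at that point \cite[Theorems IV.5.22, IV.5.31]{Ka}. So the nullity takes its minimal value outside a discrete subset of $\C$. This value is zero, since $\mathsf T(\i\varsigma)$ is injective by Lemma \ref{lem:limit} (ii) and Proposition \ref{prop:somm}.
\end{proof}

\subsection{Bounds around the hydrogen levels}

Call $\delta\in\,]0,\frac12[$ \emph{admissible} if $\cot\pi\zeta\notin\Sigma$ whenever $|\zeta|=\delta$. All but countably many $\delta$ are admissible. Put
\[
\omega(\nu)=(\mu^2-Z^2/\nu^2)^{1/2}.
\]

\begin{prop}\label{prop:circle}
Let $\delta$ be admissible. There is $C$ such that for large $n$ and $|\nu-n|=\delta$
\[
\|u\|_{-,n}\leq C\|P(\omega(\nu))u\|_{+,n}
\]
for all $m$-sections $u\in H^\infty$ such that $P(\omega(\nu))u$ vanishes on $X_{R_0+3}$.
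\end{prop}

\begin{proof}
Otherwise there are, along a sequence $n\to\infty$, numbers $\nu_n=n+\zeta_n$ with $|\zeta_n|=\delta$ and $\zeta_n\to\zeta$, and sections $u_n$ as in the statement, such that
\[
\|u_n\|_{-,n}=1,\qquad \|f_n\|_{+,n}\to0,\qquad f_n:=P(\omega(\nu_n))u_n .
\]
Elliptic estimates on unit balls give $\|\chi\partial_x^\gamma u_n\|_{-,n}\leq C$ for $|\gamma|\leq2$. By Proposition \ref{prop:fred} (ii) and ellipticity on the end, a subsequence converges in $H^2_{\rm loc}$ to some $u\in\mathcal N$.

With $E_n=-Z^2/\nu_n^2$, formula \eqref{eq:end} gives $\chi u_n=G_{\nu_n}F_n$, where
\[
F_n=\sqrt{|g|}\,f_n+[H_Z,\chi]u_n-\chi\big(Q(\omega(\nu_n))-4ME_n/r\big)u_n .
\]
The coefficients in the last term are bounded by $C\varrho_n^{-2}$. So the part of this term in $r>R$ has $\|\cdot\|_{+,n}$-norm at most $C\min(R,n^2)^{2\beta-2}$. It follows that $\|F_n-\mathsf Cu\|_{+,n}\to0$.

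Lemmas \ref{lem:bound} and \ref{lem:limit} now give $\chi u=G(\cot\pi\zeta)\mathsf Cu$. Since $\delta$ is admissible, $u=0$. Then $\|F_n\|_{+,n}\to0$, and Lemma \ref{lem:bound} gives $\|\chi u_n\|_{-,n}\to0$. Also $(1-\chi)u_n\to0$. This contradicts the normalization.
\end{proof}

\section{Growing modes}\label{sec:modes}

In this section we first determine the sign of $\Im\omega$ for modes near the threshold. Then we construct such modes and lift them to the black string.

\subsection{Location of the frequencies}

\begin{prop}\label{prop:sign}
Every mode of type $(\omega,m)$ with $\omega$ sufficiently close to $\mu$ has $\varsigma\Im\omega>0$.
\end{prop}

\begin{proof}
For a mode we can let $R\to\infty$ in \eqref{eq:balance}:
\begin{equation}\label{eq:balance2}
2\Im\omega\int_XJ^t\,\d v=(m\Omega-\Re\omega)\int_{\partial X}\alpha_1q\,\frac{\d v}{\d s}.
\end{equation}
If $\omega\in\cO$ is real, then $q=0$, which contradicts Proposition \ref{prop:uc}. So there is no mode with a real frequency in $\cO$.

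Let $u_l$ be modes with $\|u_l\|=1$ and frequencies $\omega_l\to\mu$. By \eqref{eq:apriori} they are bounded in every $H^j$. A weak limit point lies in $H^\infty$ and solves \eqref{eq:field} with $\omega=\mu$, so it is zero. Hence $u_l\to0$ in $C^\infty$ on compact subsets of $X$.

Now \eqref{eq:end} gives $\|\Delta_x\chi u_l\|\to0$, and therefore $\|\partial_x\chi u_l\|\to0$. The constraint $\Div u_l=0$ gives $\|\chi(u_l)_{0A'}\|\to0$. By Proposition \ref{prop:flux} (i) and the definition of $j$,
\[
\int_XJ^t\,\d v=\Re\omega_l\,\|u_l\|^2+o(1)\to\mu .
\]
So the integral on the left of \eqref{eq:balance2} is positive for all modes close to the threshold. Thus $\varsigma\Im\omega\geq0$, and equality has been excluded.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\delta$ be admissible. We claim that for all large $n$ there is a mode of frequency $\omega(\nu)$ with $|\nu-n|\leq\delta$. Suppose that this fails along a sequence $n\to\infty$.

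\textbf{Step I} (circular orbits). For $n>|m|$ let $\psi_n$ be the normalized hydrogen eigenfunction proportional to $r^{n-1}\e^{-Zr/n}Y_{n-1}^m(x/r)$. It satisfies $H_Z\psi_n=-Z^2n^{-2}\psi_n$. Its radial probability density is proportional to $r^{2n}\e^{-2Zr/n}$. So its mass is exponentially small where $r/n^2$ lies outside a fixed neighbourhood of $1/Z$.

Take $\theta\in C_c^\infty(]0,\infty[)$ equal to $1$ near $1/Z$, and put $\varphi_n=\theta(r/n^2)\psi_n$. By elliptic estimates on balls of radius $n$,
\[
\|\varphi_n\|\to1,\qquad \|\partial_x^\gamma\varphi_n\|=O(n^{-|\gamma|}),\qquad \|(H_Z+Z^2/n^2)\varphi_n\|_{H^2}=O(n^{-\infty}).
\]
For $p=0,1,2$ let $\mathsf e$ be $1$, $\d x^3$ and $2(\d x^3)^2-(\d x^1)^2-(\d x^2)^2$, respectively. Then $u_n=\varphi_n\mathsf e$ is an $m$-section supported where $r\sim n^2$. Put $f_n=P(\omega(n))u_n$. By \eqref{eq:end},
\begin{equation}\label{eq:quasi}
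\|f_n\|_{H^2}=O(n^{-4}),\qquad \|f_n\|_{+,n}=O(n^{2\beta-4}).
\end{equation}
The tensor $\mathsf e$ is constant and has no time components, and for $p=2$ its Euclidean trace vanishes. So $\Div u_n$ and $\tr u_n$ are $O(n^{-1})$ in every $H^j$. Hence $\|\Pi(\omega(n))u_n-u_n\|=O(n^{-1})$ and
\begin{equation}\label{eq:lower}
\|\Pi(\omega(n))u_n\|_{-,n}\geq cn^{-2\beta}.
\end{equation}

\textbf{Step II} (holomorphy). For $|\nu-n|<\frac12$ and large $n$ we have $\omega(\nu)\in\cO\setminus[\mu,\infty[$. By Propositions \ref{prop:fred} and \ref{prop:circle}, $P(\omega(\nu)):\mathcal X_1\to\mathcal X_0$ is invertible on the circle $|\nu-n|=\delta$. By the analytic Fredholm theorem
\[
v(\nu)=\Pi(\omega(\nu))P(\omega(\nu))^{-1}f_n
\]
is meromorphic in $|\nu-n|<\frac12$. Its Laurent coefficients lie in $H^\infty$ by Proposition \ref{prop:fred} (i). By \eqref{eq:proj}, with all operators taken at $\omega(\nu)$,
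\begin{equation}\label{eq:v}
Pv=\Pi f_n,\qquad \Div v=D'f_n,\qquad \tr v=D''f_n .
\end{equation}
The right hand sides are holomorphic. At a pole of $v$ the leading Laurent coefficient would therefore be a mode. By our assumption $v$ is holomorphic near the disc $|\nu-n|\leq\delta$.

At $\nu=n$ the section $\Pi(\omega(n))u_n$ also solves \eqref{eq:v}. Since there is no mode of frequency $\omega(n)$, we have $v(n)=\Pi(\omega(n))u_n$.

\textbf{Step III} (contradiction). On the circle, Proposition \ref{prop:circle} and \eqref{eq:quasi} give $\|P(\omega(\nu))^{-1}f_n\|_{-,n}=O(n^{2\beta-4})$. The same bound holds for the derivatives of order at most four, by Proposition \ref{prop:fred} (ii), ellipticity on the end and \eqref{eq:quasi}. Since $\Pi$ has order at most four, $\|v(\nu)\|_{-,n}=O(n^{2\beta-4})$ on the circle. By the maximum principle this holds also at $\nu=n$. It contradicts \eqref{eq:lower}, because $\beta<1$.

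The claim is proved. There are arbitrarily small admissible $\delta$, so we can choose modes with frequencies $\omega_n=\omega(\nu_n)$ and $\nu_n-n\to0$. Then
\[
\omega_n=\mu-\frac{Z^2}{2\mu\nu_n^2}+O(n^{-4})=\mu-\frac{M^2\mu^3}{2n^2}+o(n^{-3}).
\]
Proposition \ref{prop:sign} gives the sign of $\Im\omega_n$. \qed

Theorem \ref{thm:kerr} follows by Example \ref{ex:kerr}.

\subsection{Proof of Theorem \ref{thm:string}}

Choose a real normalized function $\phi$ on $\cY$ with $-\Delta_\cY\phi=\mu^2\phi$ and $\mu>0$. Since $\Omega\neq0$, there is an integer $m$ with $m\Omega>\mu$. Let $u$ be one of the spin $2$ modes of Theorem \ref{thm:kerr}, and put $h=\phi u$. On the Ricci-flat manifold $\cM\times\cY$ this tensor is trace free and divergence free, and $\Delta_Lh=\phi Pu=0$. So $h$ solves the linearized Einstein equations and has the stated regularity and growth.

For any smooth symmetric tensor $h$ on $\cM\times\cY$, with indices $a,b$ along $\cM$ and $i$ along $\cY$, define
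\[
h^{(2)}_{ab}=\int_\cY h_{ab}\,\phi,\qquad h^{(1)}_a=\int_\cY h_{ai}\nabla^i\phi,\qquad h^{(0)}=\int_\cY h_i{}^i\,\phi
\]
and
\[
\mathcal I(h)=h^{(2)}-\mu^{-2}\sS\big(h^{(1)}+\tfrac12\d h^{(0)}\big).
\]
Suppose that $h=\sS\xi$ is pure gauge, and put $\eta_a=\int_\cY\xi_a\phi$ and $\eta_0=\int_\cY\xi_i\nabla^i\phi$, a one-form and a function on $\cM$. Then $h^{(2)}=\sS\eta$, $h^{(1)}=\d\eta_0+\mu^2\eta$ and $h^{(0)}=-2\eta_0$. Hence $\mathcal I(h)=0$, so $\mathcal I$ is gauge invariant. For our solution $\mathcal I(\phi u)=u$, which grows like $\e^{t\Im\omega}$. \qed

\appendix

\section{A coercive estimate at the horizon}\label{app}

Here we prove Lemma \ref{lem:coerc}. The argument is a form of the commuted red-shift estimate \cite{DR,Wa}.

Let $D_0=\theta(s)\partial_s$, where $\theta\geq0$ is supported in the collar and equals $1$ near $s=0$. Let $D_1,\dots,D_d$ be covariant derivatives along vector fields tangent to $\partial X$. We choose these fields constant on the end and such that, together with $D_0$, they span $TX$. Define
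\[
\langle u,v\rangle_k=\sum_{|\gamma|\leq k}\langle D^\gamma u,D^\gamma v\rangle,
\]
where $D^\gamma$ runs through the words in $D_0,\dots,D_d$. The associated norm $\|\cdot\|_k$ is equivalent to that of $H^k$. Put
\[
e(v)^2=\int\alpha_2^{-1}\tilde{\mathsf g}(\nabla v),\qquad e_k(u)^2=\sum_{|\gamma|\leq k}e(D^\gamma u)^2 .
\]
We have $\|D_jv\|\leq Ce(v)$ for $j\geq1$. So every word of length $k+1$ other than $D_0^{k+1}$ satisfies $\|D^\gamma u\|\leq C_k(e_k(u)+\|u\|_k)$. In particular
\begin{equation}\label{eq:A1}
\|u\|_{k+1}\leq C_k\big(\|D_0^{k+1}u\|+e_k(u)+\|u\|_k\big).
\end{equation}

\textbf{Step I.} Since $\tilde{\mathsf g}(\d s,\cdot)=0$ on $\partial X$, one integration by parts produces no boundary term. For $v\in H^2$ and $w\in H^1$ it gives
\begin{equation}\label{eq:A2}
\Re\langle Lv,v\rangle\geq e(v)^2-C\|v\|_1\|v\|,\qquad |\langle Lv,w\rangle|\leq C\big(e(v)\|w\|_1+\|v\|_1\|w\|\big).
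\end{equation}
In the collar we have $2\Re\langle s\partial_s^2v,D_0v\rangle=-\int(s\theta)'|\partial_sv|^2$ and
\[
-2\Re\langle Bv,D_0v\rangle=\int_{\partial X}h_0(\nabla'v)+\int(\theta h_s)'(\nabla'v).
\]
The boundary term is nonnegative. Hence by \eqref{eq:collar}
\begin{equation}\label{eq:A3}
-\Re\langle Lv,D_0v\rangle\geq-C_0\|v\|_1^2 .
\end{equation}

\textbf{Step II.} Let $u\in H^{k+2}$. The commutator $[D^\gamma,L]$ has order at most $|\gamma|+1$, so \eqref{eq:A2} gives
\begin{equation}\label{eq:A4}
\Re\langle Lu,u\rangle_k\geq e_k(u)^2-C_k\|u\|_{k+1}\|u\|_k .
\end{equation}
Next we claim that
\begin{equation}\label{eq:A5}
-\Re\langle Lu,D_0u\rangle_k\geq(k-C_0)\|D_0^{k+1}u\|^2-C_k\|u\|_{k+1}\big(e_k(u)+\|u\|_k\big).
\end{equation}
Call a term an error if it is bounded by the last product. With $v=D^\gamma u$ we have
\[
\langle D^\gamma Lu,D^\gamma D_0u\rangle=\langle Lv,D_0v\rangle+\langle Lv,[D^\gamma,D_0]u\rangle+\langle[D^\gamma,L]u,D^\gamma D_0u\rangle .
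\]
We estimate the first term by \eqref{eq:A3}. The second is an error by \eqref{eq:A2}. If $D^\gamma\neq D_0^k$, then $\|v\|_1^2$ and the third term are errors too. If $D^\gamma=D_0^k$, then $\|v\|_1^2=\|D_0^{k+1}u\|^2$ up to an error. Moreover, by \eqref{eq:collar},
\[
[D_0^k,L]=-kD_0^{k+1}+\cdots,
\]
where each omitted term contains a tangential derivative, or is supported away from $\partial X$, or has order at most $k$. This proves \eqref{eq:A5}.

Finally, $-\Re\langle u,D_0u\rangle_k\geq-C_k\|u\|_k^2$, the boundary terms being nonnegative. Let $k\geq C_0+1$. Choose first $\Lambda$ and then $\lambda$ large. Then \eqref{eq:A1}, \eqref{eq:A4} and \eqref{eq:A5} yield
\begin{equation}\label{eq:A6}
\Re\big\langle(L+\lambda)u,(\Lambda-D_0)u\big\rangle_k\geq c_k\|u\|_{k+1}^2,\qquad u\in H^{k+2}.
\end{equation}

\textbf{Step III.} Let $k\geq C_0+2$. Uniqueness in $H^{k+1}$ follows from \eqref{eq:A6} at level $k-1$.

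For existence consider $\mathfrak b(u,v)=\langle(L+\lambda)u,(\Lambda-D_0)v\rangle_k$ with $v\in H^{k+3}$. By \eqref{eq:A2} this form extends continuously to $u\in H^{k+1}$. So $\mathfrak b(u,v)=\langle u,\mathsf Av\rangle_{k+1}$ for a linear map $\mathsf A$, and $\|\mathsf Av\|_{k+1}\geq c_k\|v\|_{k+1}$ by \eqref{eq:A6}. The Riesz theorem, applied on the closure of the range of $\mathsf A$, gives $u\in H^{k+1}$ with $\|u\|_{k+1}\leq C_k\|f\|_k$ and
\[
\mathfrak b(u,v)=\langle f,(\Lambda-D_0)v\rangle_k,\qquad v\in H^{k+3}.
\]
Let $\psi$ be a test section in the interior, and let $\phi\in H^k$ satisfy $\langle w,\phi\rangle_k=\langle w,\psi\rangle$ for all $w\in H^k$. This is a coercive Neumann problem, so $\phi\in H^\infty$. Since $D_0$ points inwards, it generates a strongly continuous semigroup on $H^{k+3}$. If $\Lambda$ was chosen large enough we can therefore take $v=(\Lambda-D_0)^{-1}\phi$. We obtain $\langle(L+\lambda)u,\psi\rangle=\langle f,\psi\rangle$, that is $(L+\lambda)u=f$. \qed

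\end{document}
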